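\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calV}{{\mathcal V}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bu}{{\mathbf u}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bPsi}{{\boldsymbol\Psi}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A threshold manifold for the critical NLS in one dimension}
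\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about the formation of singularities for
\begin{equation}\label{eq:NLS}
i\partial_t\psi+\partial_x^2\psi=-|\psi|^4\psi,\qquad x\in\R.
\end{equation}
The equation is $L^2$-critical. It is locally well-posed in $L^2$, $H^1$
and $H^2$, and an $H^1$ solution can only cease to exist if
$\|\psi_x\|_2\to\infty$, see~\cite{Caz}. It conserves mass, energy and
momentum,
\[
M=\int|\psi|^2,\qquad E=\frac12\int|\psi_x|^2-\frac16\int|\psi|^6,\qquad
\Pi={\rm Im}\int\bar\psi\psi_x .
\]
Let $Q(x)=3^{\frac14}\cosh^{-\frac12}(2x)$ be the ground state, so that
$-Q''+Q=Q^5$. The pseudo-conformal symmetry turns $e^{it}Q$ into the
solution
\begin{equation}\label{eq:S}
S(t,x)=|t|^{-\frac12}\,e^{\frac{ix^2}{4t}-\frac it}\,Q(x/t),\qquad t<0,
\end{equation}
which blows up at $t=0$. Our aim is to decide what happens to its
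perturbations. We say that $\psi$ {\em scatters} if it exists on
$[t_0,\infty)$ and belongs to $L^6([t_0,\infty)\times\R)$; then
$e^{-it\partial_x^2}\psi(t)$ converges in $H^1$. A solution with finite
blow-up time $T$ has the {\em pseudo-conformal rate} if
$(T-t)\|\psi_x(t)\|_2$ has a finite positive limit, and it has the
{\em log-log rate} if
\[
\lim_{t\to T}\frac{\|\psi_x(t)\|_2}{\|Q'\|_2}
\Big(\frac{2\pi(T-t)}{\log|\log(T-t)|}\Big)^{\frac12}=1 .
\]

\begin{theorem}\label{thm:main}
Let $t_0<0$ and define
\[
\calS:=\Big\{v\in H^2(\R)\:\Big|\:{\rm Re}\int v\,\overline{S(t_0)}=0\Big\},
\qquad \calB:=\big\{v\in\calS\:\big|\:\|v\|_{H^2}<r_0\big\}.
\]
If $r_0>0$ is small enough, there is a function $\Phi:\calB\to\R$ with
\begin{align}
|\Phi(v)|&\les\|v\|_{H^1}^2,\label{eq:quad}\\
|\Phi(v)-\Phi(\tilde v)|&\les\big(\|v\|_{H^2}+\|\tilde v\|_{H^2}\big)\,
\|v-\tilde v\|_{2}\label{eq:lip}
\end{align}
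such that for all $v\in\calB$ and $h\in[-r_0,r_0]$ the solution
of~\eqref{eq:NLS} with $\psi(t_0)=(1+h)S(t_0)+v$
\begin{itemize}
\item scatters if $h<\Phi(v)$,
\item blows up at the pseudo-conformal rate if $h=\Phi(v)$,
\item blows up at the log-log rate if $h>\Phi(v)$.
\end{itemize}
\end{theorem}

Thus, in a full neighborhood of $S(t_0)$ in $H^2$, the data which lead to
pseudo-conformal blow-up form a Lipschitz manifold of codimension one, and
this manifold is the common boundary of scattering and log-log blow-up. No
parity or spatial decay is imposed.

The two rates have a long history. Merle~\cite{Me} showed that $S$ is the only
$H^1$ blow-up solution of minimal mass, up to symmetries. Log-log solutions
were constructed by Perelman~\cite{Pe}. Merle and Rapha\"el proved that they
form an open set, and that every other blow-up solution with mass slightly
above $\|Q\|_2^2$ is at least as fast as $S$, see \cite{MR2}, \cite{Ra} and
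Theorem~\ref{thm:MR} below. Bourgain and Wang~\cite{BW} obtained solutions with
the pseudo-conformal rate and larger mass by prescribing, at the blow-up time,
a regular part which vanishes to high order at the singularity. Perelman
conjectured that this type of blow-up persists on a manifold of data of
codimension one, see~\cite{KS2}.

To our knowledge, the strongest results towards the conjecture are the
following two. Krieger and Schlag~\cite{KS2} proved a version of it in the
measurable category, for regular and localized perturbations. Their
construction does not give continuity of the graph, and it does not describe
the data off the graph. Merle, Rapha\"el and Szeftel~\cite{MRS} showed that
Bourgain--Wang solutions are limits both of scattering solutions and of
log-log solutions, along specially constructed families. For other critical
equations more is known. A threshold manifold for the critical generalized KdV
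equation is due to Martel, Merle, Nakanishi and Rapha\"el~\cite{MMNR}, and
Kim and Kwon~\cite{KK} constructed pseudo-conformal blow-up manifolds for the
self-dual Chern--Simons--Schr\"odinger equation. Theorem~\ref{thm:main} proves
Perelman's conjecture in the Lipschitz category and identifies the dynamics on
both sides of the manifold.

The space $\calS$ is tangent to the level set of the mass through $S(t_0)$.
The reason is that the instability of $S$ is not caused by an eigenvalue. It
is caused by a single number $\mu$, which measures the mass of the
concentrating core in excess of $\|Q\|_2^2$. To leading order, $\mu$ is
constant and the width $\lambda$ of the core obeys
$\lambda_{tt}=-\mu\lambda^{-3}$. For $\mu<0$ the core bounces, for $\mu=0$ it
shrinks at constant speed, and for $\mu>0$ it collapses with unbounded speed.
The resulting trichotomy holds already in the energy space.

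\begin{theorem}\label{thm:main2}
Let $t_0<0$. If $r:=\|\psi(t_0)-S(t_0)\|_{H^1}$ is small enough, then $\psi$
scatters, or blows up at the log-log rate, or blows up at the pseudo-conformal
rate. The first two cases are open in $H^1$. The first occurs if
$M<\|Q\|_2^2$ and the second if $M>\|Q\|_2^2+Cr^2$. In the third case there
are $\gamma(t),\lambda(t),z(t)$ such that, as $t\to T$,
\[
\psi(t)-\frac{e^{i\gamma(t)}}{\lambda(t)^{\frac12}}\,
Q\Big(\frac{\cdot-z(t)}{\lambda(t)}\Big)\to\psi^*\ \text{ in }L^2,\qquad
\frac{\lambda(t)}{T-t}\to c,\qquad z(t)\to z^*.
\]
Here $|T|+|c-1|+\|\psi^*\|_{H^1}\les r$ and $\psi^*(z^*)=0$.
\end{theorem}

We do not prove that the third set is a manifold in $H^1$, and we do not
treat higher dimensions.

The method comes from the work of Krieger and Schlag~\cite{KS1} on stable
manifolds for supercritical powers. Their key point is that the linearized
operator has no threshold resonance, so that radiation decays like
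$t^{-\frac32}$ near the soliton. They combine this with modulation on finite
time intervals, on which the frames to be compared stay close. We use both
devices. The linear estimates of~\cite{KS1} include the critical power, but
the nonlinear argument does not, and three changes are needed.

First, we work in the blow-up frame and without weights. The bound
$t^{-\frac32}$ enters through the vanishing of the spectral density at the
threshold. It gives a gain in local norms on each time interval during which
$\lambda$ changes by a bounded factor.

Second, the exchange of mass between core and radiation is quadratic in the
radiation, and this is too large to be integrated. We write it as the time
derivative of a localized quadratic form, up to cubic terms. This rests on the
fact, due to Buslaev and Perelman~\cite{BP}, that the sign of the linearized
operator differs from the sign of the free one by a localizing operator. A
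cancellation in the corresponding modulation equation is also central
in~\cite{KS2}.

Third, two solutions are compared at equal values of the rescaled time, as
in~\cite{MMNR}, but their radiation is compared at a common spatial scale. This
costs two derivatives and no weight. A profile with a free mass parameter was
used in~\cite{MRS}, and our classification by exit conditions follows the
pattern of~\cite{MMR}. Sections~\ref{sec:ansatz}--\ref{sec:lip} contain the
nonlinear argument, and the last two sections prove the linear estimates.

\medskip\noindent{\bf Notation:} Function spaces are regarded as real, with
$\la u,w\ra={\rm Re}\int u\bar w$ and $\omega(u,w)=\la iu,w\ra$. We put
$\|u\|_{H^{k,\nu}}=\|\la y\ra^\nu u\|_{H^k}$, $X^k=H^{k,-2}$, $Y^k=H^{k,2}$, and
\[
a=a(u):=\|u\|_{X^0},\qquad n=n(u):=\|u'\|_2+\|u\|_{X^0}.
\]
Note that $\|u\|_{X^k}\les\|\partial^ku\|_2+a$. Constants in the two theorems
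depend on $t_0$.

\section{The linearization, pseudo-conformal transforms, and modulation}
\label{sec:ansatz}

Let $f(z)=|z|^4z$, with real-linear derivative $f'(z)$, and set
\[
L:=1-\partial_y^2-f'(Q),\qquad \calV:=if'(Q),\qquad
\calL:=-iL=i(\partial_y^2-1)+\calV,\qquad \Lambda:=\tfrac12+y\partial_y .
\]
The operator $L$ acts as $L_+=1-\partial_y^2-5Q^4$ on real parts and as
$L_-=1-\partial_y^2-Q^4$ on imaginary parts. One has
\[
L_-Q=L_+Q'=0,\quad L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2Q',\quad
L_-(y^2Q)=-4\Lambda Q .
\]
Let $\rho$ be the even Schwartz solution of $L_+\rho=\frac14y^2Q$. Then
\[
\kappa:=\la Q,\rho\ra=-\tfrac18\la\Lambda Q,y^2Q\ra=\tfrac18\|yQ\|_2^2>0 .
\]
The root space of $\calL$ at zero is
$\calN={\rm span}_\R\{iQ,\Lambda Q,Q',iy^2Q,iyQ,\rho\}$, and $\omega$ is
nondegenerate on it, see~\cite{We}. Let $P_d$ be the projection onto $\calN$
along its $\omega$-orthogonal complement, and $P_c=1-P_d$.

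Our parameters are $\pi=(\gamma,\lambda,z,b,\beta,\eta)$, and
$p=(b,\beta,\eta)$ will be small. With
\[
Q_\eta:=Q+\eta\rho,\qquad W=W_p:=e^{i\beta y-iby^2/4}Q_\eta
\]
we write
\begin{equation}\label{eq:ansatz}
\psi(x)=e^{i\gamma}\lambda^{-\frac12}(W_p+u)\Big(\frac{x-z}\lambda\Big)
=:\bW(\pi)(x)+\bu(x).
\end{equation}
The derivatives $\partial_{\pi_j}\bW$ at $(\gamma,\lambda,z)=(0,1,0)$ are
\[
(e_1(p),\dots,e_6(p))=(iW,-\Lambda W,-W',\partial_bW,\partial_\beta W,
\partial_\eta W).
\]
They are Schwartz functions depending smoothly on $p$, and they form a basis
of $\calN$ for $p=0$. We require
\begin{equation}\label{eq:OC}
\omega(u,e_j(p))=0,\qquad 1\le j\le6,
\end{equation}
which is the same as $\omega(\psi-\bW(\pi),\partial_{\pi_j}\bW(\pi))=0$. Since
$\omega$ is nondegenerate on $\calN$, the implicit function theorem applies to
these equations whenever
\begin{equation}\label{eq:tube}
|p|+\|u\|_{H^1}<c_1,
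\end{equation}
where $c_1$ is a small absolute constant. Thus $\pi$ is locally a smooth
function of $\psi\in L^2$. Along an $H^1$ solution the decomposition can be
continued, with $\pi\in C^1$, for as long as~\eqref{eq:tube} holds. We
assume \eqref{eq:OC} and~\eqref{eq:tube} whenever we use~\eqref{eq:ansatz}.

Define the rescaled time by $ds=\lambda^{-2}dt$, and let
\[
m:=\Big(\gamma_s-1-\beta^2,\ \frac{\lambda_s}\lambda+b,\
\frac{z_s}\lambda-2\beta,\ b_s+b^2-\eta,\ \beta_s+b\beta,\ \eta_s\Big).
\]

\begin{lemma}\label{lem:ueq}
If $\psi$ solves~\eqref{eq:NLS}, then
\begin{equation}\label{eq:u}
u_s=\calL u+\calG u+if(u)+F,\qquad \calG:=ig_1+g_2\Lambda+g_3\partial_y,
\end{equation}
where
\begin{align*}
g&:=(1-\gamma_s,\ \lambda_s/\lambda,\ z_s/\lambda)
=(-\beta^2-m_1,\ -b+m_2,\ 2\beta+m_3),\\
F&:=i\big(f(W+u)-f(W)-f(u)-f'(Q)u\big)-\sum_jm_je_j(p)+\Psi(p),
\end{align*}
and $\Psi(p)$ is $\eta^2$ times a smooth Schwartz-valued function of $p$.
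\end{lemma}

\begin{proof}
The function $V=W+u$ solves $V_s=i(V''-V+f(V))+\calG V$. Differentiating the
phase of $W$ gives
\begin{equation}\label{eq:profile}
i(W''-W+f(W))+\calG W-W_s=-\sum_jm_je_j+\Psi,
\end{equation}
with $\Psi=ie^{i\beta y-iby^2/4}\big(Q_\eta''-Q_\eta+Q_\eta^5+
\frac14\eta y^2Q_\eta\big)$. The bracket is a polynomial in $\eta$. Its
constant term vanishes, and its linear term is
$\eta(\frac14y^2Q-L_+\rho)=0$. Now subtract.
\end{proof}

When two pairs $(p,u)$ and $(\tilde p,\tilde u)$ are compared, $\delta$
denotes the difference of corresponding quantities, as in
$\delta b=b-\tilde b$. We then use numbers $\alpha,\theta,d$ with
\begin{equation}\label{eq:atd}
\|u\|_{X^1}+\|\tilde u\|_{X^1}+|\eta|+|\tilde\eta|\le\alpha,\quad
|p|+|\tilde p|+\alpha\le\theta,\quad d:=\|\delta u\|_{H^{0,-3}} .
\end{equation}

\begin{lemma}\label{lem:modul}
The quantities $m$, $g$ and $F$ are functions of $(p,u)$. For $k=0,1,2$ and
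every $\nu$,
\begin{gather}
|m|\les a^2+\eta^2,\qquad |g|\les|p|+a,\qquad \|P_du\|_2\les|p|a,
\label{eq:m}\\
\|F\|_{H^{k,\nu}}\les(|p|+\|u\|_{X^1})\|u\|_{X^k}+\eta^2. \label{eq:F}
\end{gather}
In the situation~\eqref{eq:atd},
\begin{equation}\label{eq:dm}
|\delta m|\les\alpha(d+|\delta\eta|)+\alpha^2|\delta p|,\qquad
\|\delta F\|_{H^{0,\nu}}+\|P_d\,\delta u\|_2\les\theta d+\alpha|\delta p| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\calF(\psi)=i(\psi''+f(\psi))$, and write the system $m=0$ as
$\pi_t=Z(\pi)$. In the original variables, \eqref{eq:profile} reads
$\calF(\bW)=Z\cdot\partial_\pi\bW+\bPsi$, where $\bPsi$ is $\eta^2$ times a
smooth Schwartz-valued function of $\pi$. Differentiation in $\pi_j$ gives
\begin{equation}\label{eq:tangent}
\calF'(\bW)\partial_j\bW=Z\cdot\partial_\pi\partial_j\bW
+\partial_jZ\cdot\partial_\pi\bW+\partial_j\bPsi .
\end{equation}
With $R=f(\bW+\bu)-f(\bW)-f'(\bW)\bu$ we have
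\[
\bu_t=\calF'(\bW)\bu+iR+\bPsi-(\pi_t-Z)\cdot\partial_\pi\bW .
\]
Differentiate $\omega(\bu,\partial_j\bW)=0$ in time. Since $\calF'(\bW)$ is
skew for $\omega$, the identity \eqref{eq:tangent} and the orthogonality
conditions yield
\begin{multline*}
\sum_l(\pi_t-Z)_l\big[\omega(\partial_l\bW,\partial_j\bW)
-\omega(\bu,\partial_l\partial_j\bW)\big]\\
=\omega(iR+\bPsi,\partial_j\bW)-\omega(\bu,\partial_j\bPsi).
\end{multline*}
By symmetry we may assume $(\gamma,\lambda,z)=(0,1,0)$ at the time under
consideration. Then $\pi_t-Z=m$ and $\bu=u$. The matrix on the left is
uniformly invertible and Lipschitz in $(p,u)\in\R^3\times H^{0,-3}$. The
right-hand side is a sum of terms
\[
\eta^2\!\int\phi_p,\qquad \eta\la u,\phi_p\ra,\qquad
\la u^{j_1}\bar u^{j_2},\phi_p\ra\quad(2\le j_1+j_2\le5),
\]
where $\phi_p$ stands for Schwartz functions depending smoothly on $p$. As
$\|\la y\ra^{-2}u\|_\infty\les\|u\|_{X^1}$, the bounds on $m$, $g$ and
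$\delta m$ follow.

The first term of $F$ is $i(f'(W)-f'(Q))u$ plus monomials of degrees two to
four in $u,\bar u$ with Schwartz coefficients. The product estimate in
$H^k\cap L^\infty$ therefore gives the bounds on $F$ and $\delta F$. Those on
$P_du$ and $P_d\,\delta u$ follow from
$\omega(u,e_j(0))=\omega(u,e_j(0)-e_j(p))$.
\end{proof}

\begin{lemma}\label{lem:cons}
The conserved quantities satisfy
\begin{gather}
M=\|Q_\eta\|_2^2+\|u\|_2^2,\qquad |\beta|\les\lambda|\Pi|+\|u\|_2\,n,
\label{eq:MP}\\
\lambda^2E=\kappa(b^2-\eta)+O\big(\beta^2+|p||\eta|+|p|n+n^2\big).\label{eq:E}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:OC}, $\la u,W\ra=\omega(u,W')=0$. This gives the mass identity
and $\lambda\Pi=\beta\|Q_\eta\|_2^2+\omega(u,u')$. Next,
$\lambda^2E=E(W+u)$, and $\|u\|_6^6\les\|u\|_2^4\|u'\|_2^2$ implies
\[
E(W+u)=E(W)+\la -W''+W-f(W),u\ra+O(n^2)=E(W)+O(|p|n+n^2).
\]
Finally, $E(W)=E(Q_\eta)+\frac12\beta^2\|Q_\eta\|_2^2
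+\frac18b^2\|yQ_\eta\|_2^2$. Here $E(Q_\eta)=-\kappa\eta+O(\eta^2)$, because
$E(Q)=0$ and $E'(Q)=-Q$.
\end{proof}

\section{The linearized problem and the mass of the core}
\label{sec:lin}

Under $u\mapsto(u,\bar u)$ the operator $\calL$ becomes $-i{\mathcal H}$, where
${\mathcal H}$ is the matrix operator of~\cite{KS1} with $\sigma=2$, and $P_c$
becomes the projection called $P_s$ there. We rely on three known facts.
\begin{itemize}
\item[(L1)] $\la Lu,u\ra\sim\|u\|_{H^1}^2$ for $u\in P_cH^1$, see~\cite{We}.
\item[(L2)] The spectrum of ${\mathcal H}$ is
$\{0\}\cup(-\infty,-1]\cup[1,\infty)$, and zero has algebraic multiplicity
six. There are no embedded eigenvalues, and $\pm1$ are not resonances. See
\cite{Pe} and \cite[Proposition~9.2]{KS1}.
\item[(L3)] $\|\la y\ra^{-1}e^{s\calL}P_cu\|_\infty\les
|s|^{-\frac32}\|\la y\ra u\|_1$, see \cite[Proposition~8.1]{KS1}.
\end{itemize}
In Sections~\ref{sec:J} and~\ref{sec:decay} we deduce from them the next two
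propositions.

\begin{defi}
A real-linear operator is {\em localizing of order $q$} if it is bounded from
$H^{j,-\nu}$ to $H^{j-q,\nu}$ for all $j\in\Z$ and $\nu\ge0$.
\end{defi}

\begin{prop}\label{prop:forms}
For $k=0,1,2$ there is a symmetric operator $K_k$, localizing of order $2k-2$,
such that the forms
\[
\calE_k(u,w):=\la\partial^ku,\partial^kw\ra+\la K_ku,w\ra,\qquad
\calE_k(u):=\calE_k(u,u)
\]
are nonnegative and satisfy $\calE_k(u,\calL u)=0$ for Schwartz functions $u$.
Moreover,
\begin{equation}\label{eq:coer}
\calE_0(u)\sim\|P_cu\|_2^2,\qquad \calE_1(u)\sim n(P_cu)^2 .
\end{equation}
\end{prop}

\begin{prop}\label{prop:window}
Let $k\in\{0,1,2\}$ and $0<\theta\le1$. Put $[u]_0=\|u\|_2$, and
$[u]_k=\theta^{-\frac14}n(u)+\|\partial^ku\|_2$ for $k=1,2$. Suppose that
$u\in C(I;H^k)$ solves
\[
u_s=\calL u+(ig_1+g_2\Lambda+g_3\partial_y)u+G_1+G_2
\]
on a compact interval $I$, where $g:I\to\R^3$ is continuous,
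$|g|\le C_0\theta$ and $|I|\le C_0\theta^{-1}$. Then, with a constant
depending only on $C_0$,
\[
\|u\|_{L^2(I;X^k)}\les\sup_I\,[u]_k+\int_I[G_1]_k\,ds+\|G_2\|_{L^2(I;Y^k)}
+\|P_du\|_{L^2(I;L^2)} .
\]
\end{prop}

If $u\in C(I;H^k)$ solves $u_s=\calL u+\calG u+G$ with $G\in C(I;H^k)$, then
\begin{equation}\label{eq:ident}
\tfrac12\partial_s\calE_k(u)=kg_2\|\partial^ku\|_2^2+\la K_ku,\calG u\ra
+\calE_k(u,G).
\end{equation}
No further regularity is needed here. Undoing the phase, dilation and
translation generated by $\calG$ reduces the derivative of
$\|\partial^ku\|_2^2$ to the usual identity for the free equation with a
source in $H^k$. The term $\la K_ku,u\ra$ can be differentiated directly, since
$u_s\in H^{k-2,-1}$. The cancellation
$\la\partial^ku,\partial^k\calV u\ra+\la K_ku,\calL u\ra=0$ extends to $H^k$ by
density.

We return to a solution of~\eqref{eq:NLS} in the form~\eqref{eq:ansatz}. By
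\eqref{eq:m} and~\eqref{eq:coer},
\begin{equation}\label{eq:equiv}
\calE_0(u)\sim\|u\|_2^2,\qquad\calE_1(u)\sim n^2,\qquad
\|u''\|_2^2\les\calE_2(u)+\|u\|_{X^1}^2 .
\end{equation}
The excess mass of the core is defined by
\begin{equation}\label{eq:mu}
2\kappa\mu:=M-\|Q\|_2^2-\calE_0(u)
=2\kappa\eta+\eta^2\|\rho\|_2^2-\la K_0u,u\ra .
\end{equation}
It differs from $\eta$ by quadratic terms. The next lemma shows that its
derivative is cubic, whereas that of $\eta$ is only quadratic.

\begin{lemma}\label{lem:energy}
One has
\begin{equation}\label{eq:mus}
|\mu-\eta|\les a^2+\eta^2,\qquad |\mu_s|\les(|p|+n)a^2+\eta^2a,
\end{equation}
and, for $H^k$ solutions with $k=1,2$,
\begin{equation}\label{eq:Ek}
\Big|\lambda^{2k}\partial_s\frac{\calE_k(u)}{\lambda^{2k}}\Big|\les
(|p|+n)\|u\|_{X^k}^2+\eta^2\|u\|_{X^k}+n^2\calE_k(u).
\end{equation}
In the situation~\eqref{eq:atd},
\begin{equation}\label{eq:dmu}
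|\delta\eta|\les|\delta\mu|+\alpha d,\qquad
|\delta\mu_s|\les\theta\alpha d+\alpha^2|\delta p| .
\end{equation}
\end{lemma}

\begin{proof}
The first bounds in \eqref{eq:mus} and~\eqref{eq:dmu} come
from~\eqref{eq:mu}. Since $\la u,if(u)\ra=0$, the case $k=0$
of~\eqref{eq:ident} gives
\[
-\kappa\mu_s=\la K_0u,\calG u+if(u)\ra+\la u,F+K_0F\ra .
\]
Every term on the right is localized. In particular, $\la K_0u,\calG w\ra$ is
a bilinear form on $H^{0,-3}$ of norm $O(|g|)$. Thus Lemma~\ref{lem:modul} and
$|\delta g|\les|\delta p|+\alpha d$ give the bounds on $\mu_s$ and
$\delta\mu_s$.

The inequalities $\|u\|_\infty^4\les\|u\|_2^2n^2$ and
$\|u'\|_4^2\les\|u\|_\infty\|u''\|_2$ imply
\begin{equation}\label{eq:quintic}
\|\partial^kf(u)\|_2\les n^2\|\partial^ku\|_2,\qquad a(f(u))\les n^2a .
\end{equation}
Insert this and~\eqref{eq:F} into~\eqref{eq:ident}. Since
$g_2=\lambda_s/\lambda$ and
$\|\partial^ku\|_2^2=\calE_k(u)+O(\|u\|_{X^k}^2)$, we obtain~\eqref{eq:Ek}.
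\end{proof}

\begin{lemma}\label{lem:local}
Suppose $|I|\le C_0\theta^{-1}$ and $|p|+n\le C_0\theta$ on $I$, where $\theta$
is small in terms of $C_0$. Then, for $H^k$ solutions with $k=1,2$,
\begin{equation}\label{eq:local}
\int_I\|u\|_{X^k}^2\,ds\les\sup_I\big(\theta^{-\frac12}\calE_1(u)+\calE_k(u)
+\theta^{-1}\eta^4\big).
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:window} with $G_1=if(u)$ and $G_2=F$.
By~\eqref{eq:quintic}, $\int_I[G_1]_k\les\theta\sup_I[u]_k$. By \eqref{eq:m}
and~\eqref{eq:F}, $\|F\|_{Y^k}+\|P_du\|_2\les\theta\|u\|_{X^k}+\eta^2$. Absorb
the term $\theta\|u\|_{X^k}$ and use~\eqref{eq:equiv}.
\end{pro<br>of}

\section{Following the solution: The three regimes}
\label{sec:tri}

On compact subintervals of $(-\infty,0)$ the flow near $S$ is Lipschitz in
$L^2$, $H^1$ and $H^2$. It therefore suffices to prove
Theorem~\ref{thm:main2} for $t_0=-\lambda_0$ with $\lambda_0$ small. We
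normalize $s(t_0)=s_0:=\lambda_0^{-1}$. The decomposition of $S(t_0)$ has
$\lambda=b=\lambda_0$, $\beta=\eta=0$ and $u=0$. Also $E(S)=\kappa$ and
$\Pi(S)=0$. Hence at time $t_0$
\begin{equation}\label{eq:init}
\Big|\frac\lambda{\lambda_0}-1\Big|+\Big|\frac b{\lambda_0}-1\Big|+\|u\|_2
+\frac n\lambda+\big|M-\|Q\|_2^2\big|+|E-\kappa|+|\Pi|\le\eps,
\end{equation}
where $\eps=C(\lambda_0)r$ and we may assume $r>0$. We first choose
$\lambda_0$ small, and then $\eps$ small in terms of $\lambda_0$. In this
section and the next, implicit constants are independent of both unless stated
otherwise, and $o(1)$ denotes a quantity which these choices make as small as
we wish.

Let $[t_0,t_1)$ be the largest interval on which the solution and its
decomposition exist and
\begin{equation}\label{eq:region}
\lambda<2\lambda_0,\qquad\mu<\lambda^2 .
\end{equation}
By a {\em window} we mean a subinterval $I$, in the variable $s$, with
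$\int_I\lambda\,ds\le1$. We write $\lambda_I=\sup_I\lambda$.

\begin{prop}\label{prop:apriori}
The time $t_1$ is finite, and on $[t_0,t_1)$
\begin{gather}
\|u\|_2+\lambda^{-1}(n+|\beta|)\les\eps,\qquad |b|\les\lambda,\qquad
|\eta|+|\mu|\les\min(\eps,\lambda^2),\label{eq:ap1}\\
b^2=\mu+(1+o(1))\lambda^2,\qquad b_t=-1+o(1).\label{eq:ap2}
\end{gather}
On every window,
\begin{equation}\label{eq:ap3}
\int_I\|u\|_{X^1}^2\,ds\les\eps^2\lambda_I^{\frac32},\qquad
\int_I|\mu_s|\,ds\les\eps^2\lambda_I^{\frac94}.
\end{equation}
\end{prop}

\begin{proof}
We argue by continuity, assuming $\|u\|_2+n/\lambda\le A\eps$ on an initial
subinterval. Here $A$ is a large absolute constant, chosen before $\lambda_0$.

{\bf(A):} {\em The parameters.} By \eqref{eq:MP}, $|\beta|\les\eps\lambda$,
and by~\eqref{eq:mu}, $|\mu|+|\eta|\les\eps$. From \eqref{eq:E}
and~\eqref{eq:mus},
\begin{equation}\label{eq:E2}
b^2-\mu=(1+O(\eps))\lambda^2+O\big(\beta^2+|p||\eta|+|p|n+n^2\big).
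\end{equation}
We have $|\mu|\le2\lambda^2-\mu$ and $|\eta|\les|\mu|+n^2$. Since $c_1$ is
small, the error terms can be absorbed, and $b^2+|\mu|+|\eta|\les\lambda^2$.
The error in~\eqref{eq:E2} is then $o(1)\lambda^2$. Consequently
\[
b_s=\eta-b^2+m_4=-(1+o(1))\lambda^2,
\]
which proves~\eqref{eq:ap2}. As $|b|\les\lambda_0$, the time interval has
length $O(\lambda_0)$.

{\bf(B):} {\em Counting windows.} Since $|\lambda_s/\lambda|\les\lambda$, on a
window we have $\lambda\sim\lambda_I$ and $|I|\les\lambda_I^{-1}$. Cut the
subinterval into consecutive windows with $\int_I\lambda\,ds=1$, except for the
last one. Using $|b|\les\lambda$ and $b$ as variable of integration,
\begin{equation}\label{eq:count}
\sum_I\lambda_I^{\frac14}\les\lambda_0^{\frac14}+\int\lambda^{-\frac34}\,dt
\les\lambda_0^{\frac14}+\int_{|b|\les\lambda_0}|b|^{-\frac34}\,db
\les\lambda_0^{\frac14}.
\end{equation}

{\bf(C):} {\em The radiation.} Note that $\eta^2\les\eps\lambda^2$.
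Lemma~\ref{lem:local} with $\theta=\lambda_I$ gives
$\int_I\|u\|_{X^1}^2\les A^2\eps^2\lambda_I^{3/2}$. By \eqref{eq:mus},
\eqref{eq:Ek} and the Cauchy--Schwarz inequality,
\[
\int_I\Big(|\mu_s|+\Big|\lambda^2\partial_s\frac{\calE_1(u)}{\lambda^2}\Big|
\Big)ds\les A^2\eps^2\lambda_I^{\frac52}+A\eps^2\lambda_I^{\frac94}
+A^4\eps^4\lambda_I^3\les A^2\eps^2\lambda_I^{\frac94}.
\]
Recall that $\partial_s\calE_0(u)=-2\kappa\mu_s$. Summing by means
of~\eqref{eq:count} and using~\eqref{eq:equiv}, we find
\[
\|u\|_2^2+n^2/\lambda^2\les\eps^2\big(1+A^2\lambda_0^{\frac14}\big).
\]
This improves the assumption if $A$ is large and $\lambda_0$ is small.
\end{proof}

These bounds keep the solution well inside~\eqref{eq:tube}. Hence either $t_1$
is the blow-up time, or the solution exists at $t_1$ and one of the
inequalities~\eqref{eq:region} becomes an equality. The next three lemmas
treat these possibilities. We write $I_s=[s,2s]$.

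\begin{lemma}\label{lem:trapped}
Suppose that $t_1=T$ is the blow-up time. Then $\psi$ has the pseudo-conformal
rate and the asymptotics stated in Theorem~\ref{thm:main2}. The variable $s$
ranges over $[s_0,\infty)$, and
\begin{gather}
s\lambda=1+O(\eps),\qquad sb=1+O(\eps),\qquad |\mu|+|\eta|\les\eps^2s^{-2},
\label{eq:tr1}\\
\|u\|_{L^2(I_s;X^1)}\les\eps s^{-\frac34}.\label{eq:tr2}
\end{gather}
\end{lemma}

\begin{proof}
We have $\lambda\|\psi_x\|_2=\|Q'\|_2+O(\lambda)$. Thus $\lambda$, $b$ and
$\mu$ tend to zero as $t\to T$. By~\eqref{eq:ap2}, $T-t\sim b\les\lambda$. On
the other hand $\lambda_t=(m_2-b)/\lambda$ is bounded, so that
$\lambda\les T-t$. Hence $\lambda\sim T-t\sim s^{-1}$, and $I_s$ is a union of
boundedly many windows. Now \eqref{eq:ap3} gives~\eqref{eq:tr2} and, upon
integration from infinity, $|\mu|\les\eps^2s^{-9/4}$. The bound on $\eta$
follows from~\eqref{eq:mus}. Next,
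\[
\Big(\frac b\lambda\Big)_s=\frac{\eta+m_4-bm_2}\lambda
=O\big(s|\mu|+sa^2\big),
\]
and the right-hand side has norm $O(\eps^2s^{-1/4})$ in $L^1(I_s)$. Therefore
$b/\lambda=1+O(\eps)$, and this ratio has a limit $c$. It follows that
$\lambda_t=-1+O(\eps)$ and $\lambda_t\to-c$. This gives the rate and
$|T|\les\eps$. Since $(1/\lambda)_s=-\lambda_t$, it also
completes~\eqref{eq:tr1}. The center converges because
$z_t=(2\beta+m_3)/\lambda$ is bounded.

By \eqref{eq:ap1}, $\|\bu\|_{H^1}\les\eps$. By \eqref{eq:u},
$\bu_t=i\bu_{xx}+if(\bu)+G$ with
\[
\|G\|_{H^{-1}}\les\|G\|_1=\lambda^{-\frac32}\|\calV u+F\|_1\les
\eps(T-t)^{-\frac12}.
\]
Thus $\bu(t)$ converges in $H^{-1}$, and by interpolation in
$L^2\cap L^\infty$, to some $\psi^*$ with $\|\psi^*\|_{H^1}\les\eps$. Finally,
$|\bu(t,z(t))|\les\lambda^{-1/2}n\to0$ and $W_p\to Q$ in $L^2$.
\end{proof}

\begin{lemma}\label{lem:scat}
If $\lambda(t_1)=2\lambda_0$, then $\psi$ scatters, and $\mu<0$ at some time in
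$[t_0,t_1]$.
\end{lemma}

\begin{proof}
At $t_1$ we have $\lambda_s\ge0$ and $|\mu|\les\eps$. So \eqref{eq:ap2} forces
$b\in[-3\lambda_0,-\lambda_0]$. In particular $b$ vanishes at some earlier
time, and there $\mu<0$ by~\eqref{eq:ap2}.

Up to phase, scaling and translation, $\psi(t_1)$ is within $O(\eps)$ in $L^2$
of the compact family $\{e^{-iby^2/4}Q:-3\lambda_0\le b\le-\lambda_0\}$. Up to
the same symmetries, its members are the values of the solution
$\overline{S(-t)}$ at $t=|b|$. They scatter, because
$\|S(-t)\|_6^6=t^{-2}\|Q\|_6^6$. The data with a forward global solution in
$L^6_{t,x}$ form an open subset of $L^2$, see \cite[Section~3]{KV}. Hence
$\psi$ scatters if $\eps$ is small in terms of~$\lambda_0$.
\end{proof}

In the remaining case we prove blow-up directly. The following result of Merle
and Rapha\"el then identifies the rate.

\begin{theorem}[\cite{Ra}, \cite{MR2}; see also \cite{MR1}]\label{thm:MR}
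There is $\alpha^*>0$ with this property. If an $H^1$ solution
of~\eqref{eq:NLS} with $0<M-\|Q\|_2^2<\alpha^*$ blows up at a finite time $T$,
then either it has the log-log rate, or
$\liminf_{t\to T}(T-t)\|\psi_x(t)\|_2>0$. The data in this mass range which
lead to log-log blow-up form an open subset of $H^1$.
\end{theorem}

\begin{lemma}\label{lem:loglog}
If $\mu(t_1)=\lambda(t_1)^2$, then $\psi$ blows up at the log-log rate.
\end{lemma}

\begin{proof}
At $t_1$ we have $0\le(\mu-\lambda^2)_s=2b\lambda^2+o(1)\lambda^3$ and
$b^2=(2+o(1))\lambda^2$. Thus $b>0$. The ratio $\chi:=\calE_1(u)/\mu$ is
$O(\eps^2)$ there. Follow the solution beyond $t_1$ for as long as
\begin{equation}\label{eq:region2}
\mu>\lambda^2/2,\qquad\chi<\eps^{\frac18}.
\end{equation}
Both $\mu$ and $\calE_0(u)$ are nonnegative, so \eqref{eq:mu} gives
$\mu+\|u\|_2^2\les\eps$. By~\eqref{eq:MP}, $n+|\beta|=o(1)\mu^{1/2}$. Now
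\eqref{eq:E2}, \eqref{eq:m} and~\eqref{eq:mus} show that
\[
b=(1+o(1))(\mu+\lambda^2)^{\frac12}\sim\mu^{\frac12},\qquad
\frac{\lambda_s}\lambda=-(1+o(1))b,\qquad\frac{\mu_s}\mu=o(1)b .
\]
In particular, \eqref{eq:tube} persists and
\begin{equation}\label{eq:growth}
(\mu/\lambda^2)_s\ge b\,\mu/\lambda^2 .
\end{equation}
On an interval $I$ with $\int_Ib\,ds\le1$, the function $b$ is comparable to a
constant $b_I\les\eps^{1/2}$. Lemma~\ref{lem:local} with $\theta=b_I$ gives
$\int_I\|u\|_{X^1}^2\les b_I^{3/2}$. Hence the right-hand side of~\eqref{eq:Ek}
with $k=1$ has integral $O(b_I^{5/2})$ over $I$. Dividing by $\mu$, we obtain
\[
\chi_s\le-b\chi+\zeta,\qquad \int_I|\zeta|\,ds\les b_I^{\frac12}
\les\eps^{\frac14}.
\]
Integration with the factor $\exp\int b\,ds$ and summation of a geometric
series give $\chi\les\eps^{1/4}$. Together with~\eqref{eq:growth}, this shows
that \eqref{eq:region2} holds for the rest of the lifespan.

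Now $\lambda_t=-(1+o(1))(1+\mu/\lambda^2)^{1/2}\le-1$. The lifespan therefore
ends at a finite time $T$, and $\lambda\sim\|\psi_x\|_2^{-1}\to0$. This forces
$\int b\,ds=\infty$, so that $\mu/\lambda^2\to\infty$ by~\eqref{eq:growth}.
Thus $\lambda_t\to-\infty$ and $(T-t)\|\psi_x\|_2\to0$. Since
$0<M-\|Q\|_2^2\le\eps$, Theorem~\ref{thm:MR} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
The three lemmas give the trichotomy and the asymptotics, and the openness
statements were quoted above. On $[t_0,t_1)$ we have
$0\le M-\|Q\|_2^2-2\kappa\mu\les\eps^2$. If $M<\|Q\|_2^2$, then $\mu$ is
negative and bounded away from zero. This excludes the cases of
Lemmas~\ref{lem:trapped} and~\ref{lem:loglog}. If $M-\|Q\|_2^2>C\eps^2$ with
$C$ large, then $\mu$ is positive and bounded away from zero. This excludes
the cases of Lemmas~\ref{lem:trapped} and~\ref{lem:scat}.
\end{proof}

\section{Comparing two solutions: The Lipschitz bound}
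\label{sec:lip}

We keep the conventions of the previous section, but now $\eps$ is
$C(\lambda_0)$ times a bound for the $H^2$ distance of the data from $S(t_0)$.
In addition to~\eqref{eq:init} we may then assume
\begin{equation}\label{eq:init2}
\calE_2(u(s_0))\le\eps^2s_0^{-\frac52}.
\end{equation}
Call an $H^2$ solution with such data {\em trapped} if it falls under
Lemma~\ref{lem:trapped}, that is, if it has the pseudo-conformal rate.

\begin{prop}\label{prop:diff}
Any two trapped solutions satisfy
\[
|M(\psi)-M(\tilde\psi)|\le C(\lambda_0)\,\eps\,
\|\psi(t_0)-\tilde\psi(t_0)\|_2 .
\]
\end{prop}

We first show how this implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In this proof constants depend on $t_0$. The mass is conserved and the flow
near $S$ is Lipschitz on compact time intervals, so
Proposition~\ref{prop:diff} holds for every $t_0<0$. The data of the theorem
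have mass
\begin{equation}\label{eq:massdata}
M=(1+h)^2\|Q\|_2^2+\|v\|_2^2 .
\end{equation}
Fix $v\in\calB$. By Theorem~\ref{thm:main2}, $h=-r_0$ gives scattering and
$h=r_0$ gives log-log blow-up. These two behaviors are open and mutually
exclusive, so some $h\in(-r_0,r_0)$ gives the pseudo-conformal rate. For any
such $h$ we have $|M-\|Q\|_2^2|\les h^2+\|v\|_{H^1}^2$, and thus
$|h|\les\|v\|_{H^1}^2$.

If $(h,v)$ and $(\tilde h,\tilde v)$ are two such pairs, then
\eqref{eq:massdata} and Proposition~\ref{prop:diff} yield
\[
|h-\tilde h|\les\big(\|v\|_{H^2}+\|\tilde v\|_{H^2}\big)
\big(|h-\tilde h|+\|v-\tilde v\|_2\big).
\]
For small $r_0$ this shows that $h=:\Phi(v)$ is unique and
satisfies~\eqref{eq:lip}. Each of the intervals $[-r_0,\Phi(v))$ and
$(\Phi(v),r_0]$ is covered by the two open cases. By connectedness, the
behavior on each is that of its endpoint $\mp r_0$.
\end{proof}

The second derivative of the data is needed only for the following bound.

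\begin{lemma}\label{lem:H2}
A trapped solution satisfies $\|u''\|_{L^1(I_s;L^2)}\les\eps s^{-\frac14}$ for
$s\ge s_0$.
\end{lemma}

\begin{proof}
The solution stays in $H^2$ throughout its lifespan. Fix $\bar s$, and let
$D^2$ be the supremum of $s^{5/2}\calE_2(u)$ over $[s_0,\bar s]$. On
$I=I_s\cap[s_0,\bar s]$, Lemma~\ref{lem:local} gives
\[
\int_I\|u\|_{X^2}^2\les\eps^2s^{-\frac32}+D^2s^{-\frac52}.
\]
Use \eqref{eq:Ek} with
$\eta^2\|u\|_{X^2}\le s^{-1}\|u\|_{X^2}^2+s\eta^4$. The variation of
$\lambda^{-4}\calE_2(u)$ on $I$ is then at most
\[
Cs^4\big(\eps^2s^{-\frac52}+D^2s^{-\frac72}\big)\le
Cs^{\frac32}(\eps^2+\lambda_0D^2).
\]
Sum over dyadic intervals and use~\eqref{eq:init2}. This gives
$D^2\les\eps^2+\lambda_0D^2$, whence $D\les\eps$. By~\eqref{eq:equiv},
$\|u''\|_2\les\eps s^{-5/4}+\|u\|_{X^1}$, and \eqref{eq:tr2} finishes the
proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:diff}]
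We regard each solution as a function of its own rescaled time
$s\in[s_0,\infty)$ and take differences at equal $s$. By~\eqref{eq:tr1},
$\ell:=\tilde\lambda/\lambda=1+O(\eps)$ for all $s$. Set
\[
(\calD_\ell v)(y):=\ell^{-\frac12}v(y/\ell),\qquad U:=\calD_\ell\tilde u,
\qquad w:=u-U .
\]
The dilation removes the term $\delta g_2\,\Lambda\tilde u$, which would
require a weight, from the equation for the difference. Define
\begin{multline*}
N:=\sup_{s\ge s_0}\Big\{s^{-1}|\ell-1|+|\delta b|+|\delta\beta|+s|\delta\mu|\\
+s^{-\frac34}\big(\|w(s)\|_2+\|w\|_{L^2(I_s;X^0)}\big)\Big\}.
\end{multline*}
This is finite by \eqref{eq:ap1} and~\eqref{eq:tr1}. Let $N_0$ be the value of
$|\ell-1|+|\delta b|+|\delta\beta|+\|w\|_2$ at $s_0$. At that time
\[
w(y)=\lambda^{\frac12}\big(e^{-i\gamma}\bu(\lambda y+z)
-e^{-i\tilde\gamma}\tilde\bu(\lambda y+\tilde z)\big).
\]
The parameters are Lipschitz functions of the data in $L^2$, and $\tilde\bu$
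is bounded in $H^1$. Hence
\begin{equation}\label{eq:N0}
N_0\le C(\lambda_0)\|\psi(t_0)-\tilde\psi(t_0)\|_2 .
\end{equation}
We will show that $N\les N_0$.

{\bf(A):} {\em Local norms.} Let $\alpha(s)$ be given by equality
in~\eqref{eq:atd}, and take $\theta=C/s$. By \eqref{eq:ap1} and
Lemma~\ref{lem:trapped},
\[
\alpha\les\eps s^{-1},\qquad\|\alpha\|_{L^2(I_s)}\les\eps s^{-\frac34}.
\]
Since $\|(1-\calD_\ell)\tilde u\|_{H^{0,-3}}\les|\ell-1|\,\|\tilde u\|_{X^1}$,
we have $d\les\|w\|_{X^0}+Ns\alpha$. Therefore
\begin{equation}\label{eq:d}
d(s)+\|d\|_{L^2(I_s)}\les Ns^{\frac34},\qquad\int_{I_s}\alpha d\les\eps N .
\end{equation}
Now \eqref{eq:dmu} and~\eqref{eq:dm} give $|\delta\eta|\les N/s+\alpha d$ and
\begin{equation}\label{eq:dm2}
|\delta p|+|\delta g|\les N,\qquad
\int_{I_s}|\delta m|\les\int_{I_s}\big(\alpha d+\alpha Ns^{-1}+\alpha^2N\big)
\les\eps N .
\end{equation}

{\bf(B):} {\em The unstable parameter.} By \eqref{eq:dmu} and~\eqref{eq:d},
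$\int_{I_s}|\delta\mu_s|\les\eps Ns^{-1}$. Both $\mu$ and $\tilde\mu$ vanish
at infinity, so we integrate from there and obtain
\begin{equation}\label{eq:dmu2}
s|\delta\mu|\les\eps N,\qquad
|\delta\eta(s)|+\int_{I_s}|\delta\eta|\les\eps N .
\end{equation}

{\bf(C):} {\em The other parameters.} These are integrated forward. We have
\begin{gather*}
(\delta b)_s+(b+\tilde b)\,\delta b=\delta\eta+\delta m_4,\qquad
(\delta\beta)_s+b\,\delta\beta=-\tilde\beta\,\delta b+\delta m_5,\\
(\log\ell)_s=\delta b-\delta m_2 .
\end{gather*}
In the first line the right-hand sides are $O(\eps N)$ in $L^1(I_s)$, and
$b,\tilde b\ge1/(2s)$. The contributions of earlier dyadic intervals thus decay
geometrically, and $|\delta b|+|\delta\beta|\les N_0+\eps N$. The last equation
then gives $s^{-1}|\ell-1|\les N_0+\eps N$.

{\bf(D):} {\em The equation for $w$.} Note that
\[
\partial_s\calD_\ell=(g_2-\tilde g_2)\Lambda\calD_\ell,\qquad
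\calD_\ell\partial_y=\ell\,\partial_y\calD_\ell,\qquad
\calD_\ell f(\tilde u)=\ell^2f(U).
\]
Hence \eqref{eq:u} gives $w_s=\calL w+\calG w+G_1+G_2$, where
\begin{align*}
G_1&=i(1-\ell^2)U''+i\,\delta g_1\,U+(g_3-\ell\tilde g_3)U'
+i\big(f(u)-\ell^2f(U)\big),\\
G_2&=(\calV\calD_\ell-\calD_\ell\calV)\tilde u+(1-\calD_\ell)\tilde F+\delta F .
\end{align*}
We estimate the four terms of $G_1$ in $L^1(I_s;L^2)$. The first is
$O(Ns\cdot\eps s^{-1/4})$ by Lemma~\ref{lem:H2}. The second is $O(\eps N)$,
since $|\delta g_1|\les\eps Ns^{-1}+|\delta m|$. The third is $O(\eps N)$, since
$|g_3-\ell\tilde g_3|\les N$ and $\|U'\|_2\les\eps s^{-1}$. The fourth is
$O(\eps N)$, since $\|u\|_\infty^4+\|U\|_\infty^4\les\eps^4s^{-2}$. Thus
\begin{equation}\label{eq:G1}
\|G_1\|_{L^1(I_s;L^2)}\les\eps Ns^{\frac34}.
\end{equation}
The first two terms of $G_2$ and the function $P_d(\tilde u-U)$ are
$O(|\ell-1|\alpha)$ in $Y^0$; for the second term we use~\eqref{eq:F} with
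$k=1$. Together with~\eqref{eq:dm} this gives
$\|G_2\|_{Y^0}+\|P_dw\|_2\les s^{-1}d+Ns\alpha$. Since $s^{-1}\le\lambda_0$ and
$\eps\le\lambda_0$, we conclude that
\begin{equation}\label{eq:G2}
\|G_2\|_{L^2(I_s;Y^0)}+\|P_dw\|_{L^2(I_s;L^2)}+\|P_dw(s)\|_2
\les\lambda_0Ns^{\frac34}.
\end{equation}

{\bf(E):} {\em The bounds on $w$.} By \eqref{eq:ident} with $k=0$,
\[
|\partial_s\calE_0(w)|\les s^{-1}\|w\|_{X^0}^2+\|w\|_2\|G_1\|_2
+\|w\|_{X^0}\|G_2\|_{Y^0}.
\]
The integral of the right-hand side over $I_s$ is $O(\lambda_0N^2s^{3/2})$. Sum
over dyadic intervals and use \eqref{eq:coer} and~\eqref{eq:G2}. This yields
\[
s^{-\frac34}\|w(s)\|_2\les N_0+\lambda_0^{\frac12}N .
\]
By Proposition~\ref{prop:window} with $k=0$, \eqref{eq:G1}
and~\eqref{eq:G2}, the same bound holds for $s^{-3/4}\|w\|_{L^2(I_s;X^0)}$.

Steps (B), (C) and (E) show that $N\les N_0+\lambda_0^{1/2}N$. Hence
$N\les N_0$. Finally, evaluate the mass identity~\eqref{eq:MP} at $s_0$. As
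$\|U\|_2=\|\tilde u\|_2$, we obtain from~\eqref{eq:dmu2}
\[
|M(\psi)-M(\tilde\psi)|\les|\delta\eta(s_0)|+\eps\|w(s_0)\|_2\les\eps N_0 ,
\]
and \eqref{eq:N0} completes the proof.
\end{proof}

\section{The complex structure of the linearized NLS}
\label{sec:J}

It remains to prove Propositions~\ref{prop:forms} and~\ref{prop:window}. The
group $e^{s\calL}$ preserves $P_cH^1$ and the form $\la Lu,u\ra$. By (L1) this
form is an equivalent scalar product on $P_cH^1$, for which $\calL$ is
skew-adjoint. By (L2), its polar decomposition there is
\[
\calL=-J|\calL|,\qquad|\calL|\ge1,\qquad J^2=-1,
\]
where $J$ is orthogonal and commutes with $\calL$. We extend $J$ by zero on
$\calN$. For the free operator $\calL_0=-i(1-\partial_y^2)$, the same
construction gives multiplication by $i$. The next lemma is a version, with a
gain of derivatives, of the observation from~\cite{BP} mentioned in the
introduction.

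\begin{lemma}\label{lem:K}
The operator $K:=J-i$ is localizing of order $-2$.
\end{lemma}

\begin{proof}
Choose any linear map $J_d$ of the six-dimensional space $\calN$ with
$J_d^2=-1$. Then $\calL P_c-J_dP_d=\calL_0+\calU$, where $\calU$ is localizing
of order zero. By (L2) this operator has no real eigenvalue. For $\tau\in\R$
let
\[
R_0(\tau)=(\tau-\calL_0)^{-1},\qquad R(\tau)=(\tau-\calL_0-\calU)^{-1}.
\]
On each $H^j$ the operator $R_0(\tau)\calU$ is compact, continuous in $\tau$,
and of norm $O(\la\tau\ra^{-1})$. The kernel of $1-R_0(\tau)\calU$ consists of
Schwartz eigenfunctions and is therefore trivial. Hence $R(\tau)$ is bounded
on $H^j$, uniformly in $\tau$.

On $P_cH^1$ we have
$(\tau-\calL)^{-1}=(\tau-J|\calL|)(\tau^2+|\calL|^2)^{-1}$, and similar
formulas hold on $\calN$ and for $\calL_0$. With symmetric limits of
integration, this gives $\int R\,d\tau=-\pi(J+J_dP_d)$ and
$\int R_0\,d\tau=-\pi i$ in the strong sense. Thus
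\begin{equation}\label{eq:Kint}
K=-J_dP_d-\frac1\pi\int_\R R_0(\tau)\big(\calU+\calU R(\tau)\calU\big)
R_0(\tau)\,d\tau .
\end{equation}
The middle factor is localizing of order zero, uniformly in $\tau$. The symbol
$\la\xi\ra(\tau\pm i\la\xi\ra^2)^{-1}$ and all its $\xi$-derivatives are
bounded functions of $\xi$ with values in $L^2_\tau$. By Plancherel's theorem,
\[
\int_\R\Big(\|R_0(\tau)u\|_{H^{j+1,\nu}}^2+\|R_0(\tau)^*u\|_{H^{j+1,\nu}}^2
\Big)\,d\tau\les\|u\|_{H^{j,\nu}}^2\qquad(j,\nu\in\Z).
\]
Apply \eqref{eq:Kint} to $u\in H^{j,-\nu}$ and pair with
$w\in H^{-j-2,-\nu}$. The integrand is bounded by
$C\|R_0u\|_{H^{j+1,-\nu}}\|R_0^*w\|_{H^{-j-1,-\nu}}$, and the Cauchy--Schwarz
inequality finishes the proof.
\end{proof}

In particular $J$ is bounded on every $H^{j,\nu}$. Define
\[
\calE_0(u,w):=\la-iJu,w\ra=\la u,w\ra+\la-iKu,w\ra .
\]
As $Ju$ is $\omega$-orthogonal to $\calN$, this depends only on $P_cu$ and
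$P_cw$. On $P_cH^1$ it equals $\la L|\calL|^{-1}u,w\ra$. It is therefore
symmetric, nonnegative, and invariant under $J$ and $e^{s\calL}$, and these
properties extend to $L^2$ by density. Furthermore,
\begin{equation}\label{eq:riesz}
\la u,w\ra=\calE_0(u,-Jiw)\qquad\text{for }u\in P_cL^2,\ w\in L^2 .
\end{equation}
Taking $w=u$ gives $\|u\|_2^2\les\calE_0(u)^{1/2}\|u\|_2$. This is the first
half of~\eqref{eq:coer}.

Thus $P_cL^2$ is a complex Hilbert space ${\mathfrak H}$, with norm
$\calE_0^{1/2}$ and with $J$ as the imaginary unit. The group $e^{s\calL}$ is
unitary on it. By Stone's theorem,
\[
e^{s\calL}=e^{-sJ(1+H)}\ \text{ on }{\mathfrak H},\qquad H:=J\calL-P_c,
\]
where $H$ is self-adjoint with domain $P_cH^2$. It is nonnegative, since
$\calE_0(Hu,u)=\la Lu,u\ra-\la L|\calL|^{-1}u,u\ra$. By Lemma~\ref{lem:K},
\begin{equation}\label{eq:H}
H+\partial_y^2=-f'(Q)+K\calL+P_d\quad\text{is localizing of order zero.}
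\end{equation}
We set $\calE_k(u,w):=\calE_0(H^ku,w)$. These forms are symmetric, nonnegative
and invariant under $e^{s\calL}$. By \eqref{eq:H} and Lemma~\ref{lem:K},
\[
K_k:=(1-iK)H^k-(-\partial_y^2)^k
\]
is localizing of order $2k-2$. This proves Proposition~\ref{prop:forms}, except
for the lower bound on $\calE_1$. That bound depends on the absence of a
resonance and is part of the next lemma.

\section{Local decay estimates: Fixed and moving frames}
\label{sec:decay}

We have $Y^0\subset\la y\ra^{-1}L^1$ and $\la y\ra L^\infty\subset X^0$. So
(L3) and the $L^2$ bound on $e^{s\calL}P_c$ give the case $k=0$ of
\begin{equation}\label{eq:decay}
\|e^{s\calL}P_c\|_{Y^k\to X^k}\les\la s\ra^{-\frac32},\qquad k=0,1,2 .
\end{equation}
By \eqref{eq:H},
\begin{equation}\label{eq:ell}
\|u\|_{X^2}\les\|u\|_{X^0}+\|Hu\|_{X^0}.
\end{equation}
Since $H$ commutes with the flow, the case $k=2$ follows, and $k=1$ is obtained
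by interpolation.

\begin{lemma}\label{lem:smooth}
For $u\in P_cH^1$ one has $n(u)^2\les\calE_1(u)$. In the notation of
Proposition~\ref{prop:window},
\begin{equation}\label{eq:smooth}
\|e^{s\calL}P_cu\|_{L^2([0,1/\theta];X^k)}\les[u]_k,\qquad k=0,1,2 .
\end{equation}
\end{lemma}

\begin{proof}
As $[P_cu]_k\les[u]_k$, we may assume $u=P_cu$. Define
$\bA:{\mathfrak H}\to L^2\oplus L^2$ by $\bA u=\la y\ra^{-2}(u,Ju)$. This map is
complex-linear if the target carries the complex structure
$(v,w)\mapsto(w,-v)$, and $\|\bA u\|\sim\|u\|_{X^0}$. By~\eqref{eq:riesz},
$\bA^*$ is bounded into $Y^0$. Thus \eqref{eq:decay} gives
$\|\bA e^{-sJH}\bA^*\|\les\la s\ra^{-3/2}$.

By Fourier inversion, the spectral measure of $H$, placed between $\bA$ and
$\bA^*$, has a density which is bounded and H\"older continuous of order
$\frac12$ in operator norm. This density vanishes on the negative half-line.
Hence
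\begin{equation}\label{eq:density}
\|\bA\phi(H)\|^2\les\int_0^\infty|\phi(\sigma)|^2\min(1,\sigma^{\frac12})\,
d\sigma
\end{equation}
for bounded Borel functions $\phi$. In particular, zero is not an eigenvalue
of $H$ on ${\mathfrak H}$. Applying \eqref{eq:density} to truncations of
$\sigma^{-1/2}1_{(0,\theta]}$, we find
\begin{equation}\label{eq:low}
\|1_{[0,\theta]}(H)u\|_{X^0}\les\theta^{\frac14}\calE_1(u)^{\frac12}.
\end{equation}
Take $\theta=1$ and note that $\|1_{(1,\infty)}(H)u\|_2^2\les\calE_1(u)$. This
gives $a(u)^2\les\calE_1(u)$, and then
$\|u'\|_2^2=\calE_1(u)-\la K_1u,u\ra\les\calE_1(u)$.

Kato's smoothing theorem \cite[Theorem~XIII.25]{RS} states that, for a bounded
operator $B$,
\[
\int_\R\|Be^{-sJH}u\|^2\,ds\le2\pi\sup_\Omega
\frac{\|B1_\Omega(H)\|^2}{|\Omega|}\;\|u\|_{\mathfrak H}^2,
\]
where $\Omega$ runs over bounded intervals. With $B=\bA$ we obtain
\begin{equation}\label{eq:kato}
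\|e^{s\calL}P_cu\|_{L^2(\R;X^k)}\les\|u\|_{H^k}
\end{equation}
for $k=0$, and hence for $k=2$ and $k=1$ by \eqref{eq:ell} and interpolation.
With $B=\bA1_{(\sigma,2\sigma]}(H)$ and $\sigma\le1$ we obtain
\[
\|e^{s\calL}1_{(\sigma,2\sigma]}(H)u\|_{L^2(\R;X^0)}\les
\sigma^{\frac14}\|1_{(\sigma,2\sigma]}(H)u\|_{\mathfrak H}
\le\sigma^{-\frac14}\calE_1(u)^{\frac12}.
\]
Sum this over $\sigma=2^j\theta\le1$, $j\ge0$. Use \eqref{eq:kato} for the
higher part of the spectrum, and use \eqref{eq:low} at each time for the lower
part. The result is
\[
\|e^{s\calL}u\|_{L^2([0,1/\theta];X^0)}\les
\theta^{-\frac14}\calE_1(u)^{\frac12}.
\]
Combined with \eqref{eq:ell}, and with \eqref{eq:kato} applied to $Hu$, this
gives
\begin{equation}\label{eq:X2}
\|e^{s\calL}u\|_{L^2([0,1/\theta];X^2)}\les
\theta^{-\frac14}\calE_1(u)^{\frac12}+\calE_2(u)^{\frac12}.
\end{equation}
So \eqref{eq:smooth} holds for $k=0$ and $k=2$. For $k=1$, apply \eqref{eq:X2}
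to $1_{[0,1]}(H)u$, for which $\calE_2\le\calE_1$. Apply \eqref{eq:kato} to
$1_{(1,\infty)}(H)u$, whose $H^1$ norm is $O(\calE_1(u)^{1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
After subdividing $I$ into boundedly many pieces, we may assume that
$|I|\le1/(2\theta)$ and $\int_I|g|\le c_0$, where $c_0$ is a small absolute
constant. We freeze the frame at the left endpoint of $I$. Let
$\vartheta,\ell,\zeta$ start there from $0,1,0$ and solve
$\vartheta_s=-g_1$, $\ell_s=\ell g_2$, $\zeta_s=\ell g_3$. Put
\[
w=\Gamma u,\qquad(\Gamma u)(y):=e^{i\vartheta}\ell^{-\frac12}
u\Big(\frac{y-\zeta}\ell\Big),\qquad d\tau=\ell^2\,ds .
\]
Since $|\vartheta|+|\ell-1|+|\zeta|\les c_0$, the maps $\Gamma^{\pm1}$ are
uniformly bounded for the norms $X^k$, $Y^k$ and $[\,\cdot\,]_k$. The new time
interval has length at most $1/\theta$. We have $w_s=\Gamma(u_s-\calG u)$, and
therefore
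\[
w_\tau=\calL w+(1-\ell^{-2})iw+(\ell^{-2}\Gamma\calV\Gamma^{-1}-\calV)w
+\ell^{-2}\Gamma(G_1+G_2).
\]
Substituting $i=J-K$ in the second term turns this into
\[
w_\tau=\calL w+(1-\ell^{-2})Jw+B(\tau)w+\ell^{-2}\Gamma(G_1+G_2),\qquad
\|B(\tau)\|_{X^k\to Y^k}\les c_0 .
\]
On the range of $P_c$, the first two terms generate the propagator
\[
(\cos\Theta+J\sin\Theta)\,e^{(\tau-\tau')\calL},\qquad
\Theta=\int_{\tau'}^\tau(1-\ell^{-2}),
\]
whose first factor is uniformly bounded on $X^k$. In Duhamel's formula for
$P_cw$, we estimate the initial value and $G_1$ by \eqref{eq:smooth} and
Minkowski's inequality. We estimate $Bw$ and $G_2$ by \eqref{eq:decay} and
Young's inequality. This gives
\[
\|P_cw\|_{L^2X^k}\les\sup_I\,[u]_k+\int_I[G_1]_k\,ds+\|G_2\|_{L^2Y^k}
+c_0\|w\|_{L^2X^k}.
\]
Finally, $P_d$ is given by pairings with Schwartz functions. Moving $\Gamma$
onto them shows that $\|P_dw\|_{X^k}\les\|P_du\|_2+c_0\|w\|_{X^0}$. For small
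$c_0$ the terms containing $w$ on the right are absorbed, and the proposition
follows.
\end{proof}

\end{document}
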